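\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\argmin}{arg\,min}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
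\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Langevin Dynamics with Memory: \\ Sampling Pairwise Log-Concave Models in Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi(\dd x)=Z^{-1}e^{-V(x)}\dd x$ be a probability measure on $[-1,1]^d$ whose potential
\[
V(x)=\sum_{i<j}\psi_{ij}(x_i,x_j)
\]
is a sum of arbitrary convex $L$-Lipschitz functions of two variables. We show that $\pi$ can be sampled to total variation error $\varepsilon$, and $Z$ estimated to relative error $\varepsilon$, in parallel depth $(\log(dL/\varepsilon))^{O(1)}$ and with polynomial work. We assume no smoothness, strong convexity or weak coupling, and the interactions need not be attractive. In particular, the volume of a polytope with two variables per inequality and polynomial aspect ratio has an RNC approximation scheme. The proof uses a Langevin dynamics in which the position is a best response to noisy averages of its own past, taken over logarithmically many time scales. The equation for a whole trajectory is then sectorial, and can be solved with polylogarithmically many minimum cuts.
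\end{abstract}

\section{Introduction}

A \emph{pairwise log-concave model} is a probability measure
\begin{equation}\label{eq:target}
\pi(\dd x)=\frac1Z\,e^{-V(x)}\dd x \quad\text{on } B_d:=[-1,1]^d,\qquad V(x)=\sum_{1\le i<j\le d}\psi_{ij}(x_i,x_j),
\end{equation}
in which every $\psi_{ij}$ is convex. Examples include gradient interface models \cite{BLL}, total variation and Bradley--Terry posteriors, and Gaussians with diagonally dominant precision matrix truncated to a box. Hard constraints on pairs of coordinates can be imposed by penalisation. This gives random Lipschitz functions on graphs and the uniform law on any polytope with two variables per inequality.

Markov chain methods sample such measures in polynomial time \cite{DFK}, but they do so in polynomially many consecutive steps. We ask whether this is necessary, or whether the problem lies in RNC, that is, admits a randomised algorithm of polylogarithmic depth and polynomial work. Our results answer this for the whole class.

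\begin{theorem}[Parallel sampling]\label{thm:sample}
Let the $\psi_{ij}$ be convex and $L$-Lipschitz, and be given as in Assumption \ref{ass} below. Let $\varepsilon\in(0,\frac12)$ and $N=dL/\varepsilon$. There is a randomised algorithm of depth $(\log N)^{O(1)}$ and work $N^{O(1)}$ which returns a dyadic point $\hat X\in B_d$ and a dyadic number $\sigma>0$ such that
\begin{equation}\label{eq:main}
\TV\big(\Law(\hat X+\sigma\Xi),\,\pi\big)\le\varepsilon ,
\end{equation}
where $\Xi$ is uniform on $B_d$ and independent of $\hat X$.
\end{theorem}

The same resources suffice for the normalising constant.

\begin{theorem}[Parallel integration]\label{thm:count}
In the setting of Theorem \ref{thm:sample}, there is a randomised algorithm of depth $(\log N)^{O(1)}$ and work $N^{O(1)}$ which, with probability at least $3/4$, returns $\log Z$ up to an additive error $\varepsilon$.
\end{theorem}

\begin{remark}
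A point with finitely many digits cannot be close to $\pi$ in total variation. The term $\sigma\Xi$ in \eqref{eq:main} supplies the remaining digits at random.
\end{remark}

For comparison, parallel simulation of Langevin dynamics samples a smooth, strongly log-concave target with condition number $\kappa$ in $\widetilde O(\kappa\log^2 d)$ rounds \cite{ACV}. The best bound that we know is
\begin{equation}\label{eq:picard}
O\Big(\kappa\,(1+\log\kappa)\,\log\frac{d\log(2\kappa)}{\varepsilon^2}\Big)
\end{equation}
rounds \cite[Corollary 4.3]{ZS}. These bounds apply to general potentials, but they are polylogarithmic only when $\kappa$ is. For pairwise models $\kappa$ is often polynomial in $d$, and it is infinite in the presence of kinks or walls. In Theorem \ref{thm:sample} the stiffness $L$ enters the depth only through $\log L$.

\medskip
\noindent\textbf{Outline.} Section \ref{sec:volume} states the consequence for volumes, Section \ref{sec:heuristics} explains the method, and Section \ref{sec:related} discusses earlier work. The computational model is fixed in Section \ref{sec:prelim}. Section \ref{sec:memory} reduces sampling to logarithmically many convex programs, and Section \ref{sec:cuts} solves these programs by minimum cuts. The main results are proved in Section \ref{sec:proofs}. Three auxiliary estimates are deferred to Section \ref{sec:appendix}.

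\medskip
\noindent\textbf{Notation.} We write $|\cdot|$ for the Euclidean norm, $|\cdot|_1$ for the $\ell^1$ norm, and $\|x\|_S^2=\langle x,Sx\rangle$ for a positive definite matrix $S$. The Wasserstein distances are $\cW_1$ and $\cW_2$, and $\TV(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. A function is called \emph{$L$-Lipschitz} if it is $L$-Lipschitz in each variable separately. An \emph{$\eta$-minimiser} is a point at which a function exceeds its minimum by at most $\eta$. All implied constants are universal.

\subsection{Connection to volume computation}\label{sec:volume}

Consider a convex body
\begin{equation}\label{eq:body}
\cK=\{x\in B_d:\ \chi_k(x)\le0\ \text{ for } k=1,\dots,m\},
\end{equation}
where each $\chi_k$ is a convex function of at most two coordinates.

\begin{corollary}\label{cor:volume}
Let each $\chi_k$ be $L$-Lipschitz and bounded by $L$, and let it be given by an evaluation routine as in Assumption \ref{ass}. Suppose that $r\in(0,1]$ is given and that some point $x_0\in B_d$, which need not be known, satisfies $\chi_k(x_0)\le-r$ for all $k$. Put $N=dmL/(r\varepsilon)$. In depth $(\log N)^{O(1)}$ and work $N^{O(1)}$ one can sample the uniform law on $\cK$ in the sense of \eqref{eq:main}, and estimate $\log\vol\cK$ to within $\varepsilon$ with probability at least $3/4$.
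\end{corollary}

After rescaling, this covers every polytope with two variables per inequality that lies in a known cube and contains a ball whose radius is an inverse polynomial fraction of the side. The coefficients may have any signs. One example is the fractional stable set polytope $\{x\in[0,1]^d: x_i+x_j\le1 \text{ for } ij\in E\}$ of an arbitrary graph. Curved constraints such as $x_i^2+x_j^2\le1$ are covered too. Exact volume computation is \#P-hard already for constraints of the form $x_i\le x_j$ \cite{BW}.

\subsection{Heuristics for solving a trajectory by convex optimisation}\label{sec:heuristics}

Nothing in this section is used in the proofs.

\paragraph{Trajectories as monotone equations.}
Once its noise $\zeta$ has been drawn, a Langevin trajectory $\bx=(x^t)_t$ solves an equation of the form
\begin{equation}\label{eq:heur}
A\bx+\nabla V(\bx)=\zeta,\qquad A=\partial_t ,
\end{equation}
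at all times at once. If $A$ were symmetric and positive, \eqref{eq:heur} would be the optimality condition of a convex program, and we could try to solve it without stepping through time. It would be enough for $A$ to be \emph{sectorial}, meaning that its antisymmetric part is bounded by a constant multiple of its symmetric part. For $\partial_t$, whose symbol is $i\omega$, this fails. We therefore change the dynamics.

\paragraph{Best responses to time averages.}
We introduce variables $u_0,\dots,u_J$, each tied to the position $x$ by a spring of stiffness $c_j$. The position is a best response: it minimises $V$ plus the spring energy. Each $u_j$ takes noisy gradient steps on its own spring, so it is a noisy average of past positions over a time scale $1/\theta_j$. The potential is thus handled by minimisation, and the entropy by noise in linear equations. If the springs are stiff enough in total, the equilibrium law of $x$ is close to $\pi$, whatever the time scales are.

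Eliminating the $u_j$ gives \eqref{eq:heur} again, now with symbol roughly
\[
\sum_j c_j\,\frac{i\omega}{i\omega+\theta_j}.
\]
For $c_j\propto2^j$ and $\theta_j\propto4^j$ this behaves like $(i\omega)^{1/2}$, whose argument is bounded away from a right angle. Moreover, the symmetric part of $A$ is a weighted graph Laplacian in the time variable plus a positive diagonal. The resulting convex programs are therefore again sums of functions of two variables.

\paragraph{Proof roadmap.}
We first show that the dynamics with memory reaches $\pi$ in polynomially many steps (Proposition \ref{prop:accuracy}). We then prove the sector condition with constant $10$ (Lemma \ref{lem:sector}), so that $O(\log N)$ convex programs determine the whole trajectory (Theorem \ref{thm:reduction}). Finally, we solve each program with $O(\log^2N)$ minimum cuts (Proposition \ref{prop:opt}). The difficulty in this last step is that the mixed derivative of a convex function of two variables can change sign, whereas cuts represent only one sign.

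\subsection{Related work}\label{sec:related}

\paragraph{Parallel sampling and counting.}
Polylogarithmic depth for well-conditioned targets was obtained by Shen and Lee \cite{SL} in Wasserstein distance and by Anari, Chewi and Vuong \cite{ACV} in total variation. It was sharpened to \eqref{eq:picard} by Zhou and Sugiyama \cite{ZS}. Dogariu \cite{Dog} shows that $\Omega(\log d)$ rounds of oracle queries are needed at fixed $\kappa$. Our theorems concern the depth of the entire computation, for a potential that is given term by term. Liu and Yin \cite{LY} parallelise single-site dynamics under a Dobrushin-type condition, and Harris et al.\ \cite{HKLYZ} give efficient parallel reductions from counting to sampling. For sequential polytope sampling, see \cite{GSTY} and the references there. We know of no earlier algorithm of polylogarithmic depth for the class \eqref{eq:target}, or for the polytopes in Corollary \ref{cor:volume}.

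\paragraph{Dynamics with memory, and sampling through optimisation.}
Representing a memory kernel by auxiliary variables is classical for the generalised Langevin equation \cite{Zwa,OP}. Borkowski and N\"usken \cite{BN} write underdamped Langevin dynamics as a best response to a single weighted time average, coupled to a noisy gradient player. We use a splitting of this kind with many averages. A different link between Gibbs measures and random variational problems is the dimensional reduction of Parisi and Sourlas \cite{PS}, which is proved for convex potentials in \cite{ADG}. Perturb-and-MAP methods \cite{PY} also optimise randomly perturbed energies, in general without reproducing the Gibbs law. The fixed-point iteration in Section \ref{sec:reduction} is the standard one for non-symmetric variational inequalities \cite{LS}.

\paragraph{Convex programs and cuts.}
Submodular pairwise energies on ordered labels reduce to minimum cuts \cite{HN,Ish,SF}. The doubling of variables that removes the sign restriction for two-variable inequalities is due to Hochbaum, Megiddo, Naor and Tamir \cite{HMNT}. Lemma \ref{lem:signed} combines these two known devices. The outer loop of Section \ref{sec:cuts} follows the scheme of Axiotis et al.\ \cite{AKMSV} for decomposable submodular minimisation, in which the residual terms at a dual point are replaced by multiplicative approximations that cuts can handle. Lemma \ref{lem:surrogate} supplies such approximations for arbitrary convex functions in the plane.

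\section{Assumptions and preliminaries}\label{sec:prelim}

Depth and work refer to a PRAM with access to fair random bits.

\begin{assumption}[Input]\label{ass}
The dimension $d\ge2$ and an integer $L\ge1$ are given. Each $\psi_{ij}:B_2\to\R$ is convex and $L$-Lipschitz, and is normalised by $\psi_{ij}(0)=0$. At dyadic points with $O(\log N)$ digits, it can be evaluated to accuracy $N^{-c}$, for any constant $c$, in depth $(\log N)^{O(1)}$ and work $N^{O(1)}$.
\end{assumption}

A table of values would serve equally well. We set $V=+\infty$ outside $B_d$ and put $\Lambda=dL$. For $\mu\in[0,1]$, the function
\[
V_\mu(x)=V(x)+\tfrac\mu2|x|^2
\]
is $\Lambda$-Lipschitz on $B_d$.

\paragraph{Parallel primitives.}
Arithmetic, iterated sums and products, and the evaluation of elementary functions to inverse polynomial accuracy all take polylogarithmic depth and polynomial work. The only deeper fact that we need is the following.

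\begin{theorem}[\cite{KUW}; see also \cite{MVV}]\label{thm:KUW}
A maximum flow in a directed graph whose integer capacities are written in unary can be constructed in RNC.
\end{theorem}

Reachability in the residual graph certifies that a flow is maximal and produces a minimum cut. By running independent copies in parallel, we can therefore find minimum cuts with any inverse polynomial failure probability, and failures are detected.

\begin{definition}[Pairwise convex program]\label{def:program}
A \emph{pairwise convex program} with parameters $(n,m,L)$ is the problem of minimising
\[
F(x)=\sum_{e=1}^m f_e(x_e)\quad\text{over } x\in B_n,\qquad x_e=(x_{i(e)},x_{j(e)}),\quad i(e)\ne j(e),
\]
where the $f_e:B_2\to\R$ are convex and $L$-Lipschitz, and are normalised and evaluated as in Assumption \ref{ass}. Functions of one variable are included as a special case.
\end{definition}

\section{Langevin dynamics with memory}\label{sec:memory}

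Fix $\mu\in(0,1]$, integers $J,T\ge1$ and a step size $0<h<4^{-J}$. For $j=0,\dots,J$ let
\begin{equation}\label{eq:schedule}
c_j=2^j\mu,\qquad \theta_j=4^jh,\qquad C=\sum_{j=0}^Jc_j .
\end{equation}
Let $\xi_j^t$ be independent standard Gaussian vectors in $\R^d$. Starting from $u_j^0=0$, we define
\begin{subequations}\label{eq:dyn}
\begin{align}
x^t&=\argmin_{x\in B_d}\Big\{V_\mu(x)+\sum_{j=0}^J\frac{c_j}2|x-u_j^t|^2\Big\},\label{eq:dynx}\\
u_j^{t+1}&=(1-\theta_j)u_j^t+\theta_jx^t+\sqrt{2\theta_j/c_j}\;\xi_j^t .\label{eq:dynu}
\end{align}
\end{subequations}
The algorithm will never run this recursion step by step.

\subsection{Accuracy of the dynamics}

\begin{proposition}\label{prop:accuracy}
Let $p=d(J+1)$ and assume that $C\ge\Lambda^2$. Then
\begin{equation}\label{eq:accuracy}
\cW_1(\Law(x^T),\pi)\le d^{3/2}\Big(\mu+\frac{16\Lambda}{\sqrt C}\Big)+\sqrt{\frac{2^Jp}{\mu}}\,\Big(4e^{-hT/4}+12\cdot4^J\sqrt h\Big).
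\end{equation}
\end{proposition}

\begin{proof}
We identify \eqref{eq:dyn} with an ordinary Langevin algorithm in $\R^p$. For $z\in\R^d$ define the Moreau envelope
\begin{equation}\label{eq:moreau}
V_{\mu,C}(z)=\min_{x\in B_d}\Big\{V_\mu(x)+\frac C2|x-z|^2\Big\},
\end{equation}
and let $\prox(z)$ be the minimiser. The map $\prox$ is nonexpansive, and $\nabla V_{\mu,C}(z)=C(z-\prox(z))$.

For $u=(u_0,\dots,u_J)$, let $U(u)$ be the minimum value in \eqref{eq:dynx} and $x(u)$ the minimiser. With $\bar u=C^{-1}\sum_jc_ju_j$, completing the square gives
\begin{equation}\label{eq:U}
U(u)=V_{\mu,C}(\bar u)+\sum_j\frac{c_j}2|u_j-\bar u|^2,\qquad x(u)=\prox(\bar u),\qquad \nabla_{u_j}U=c_j(u_j-x(u)).
\end{equation}
Change variables to $v_j=\sqrt{2^{-j}\mu}\,u_j$ and write $\widetilde U(v)=U(u)$. By \eqref{eq:schedule} and \eqref{eq:U}, the update \eqref{eq:dynu} becomes
\[
v^{t+1}=v^t-h\nabla\widetilde U(v^t)+\sqrt{2h}\,\xi^t,\qquad v^0=0 .
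\]

Next we bound the curvature of $\widetilde U$. For every $x\in\R^d$,
\[
|v|^2\le\sum_j2^{-j}\mu\,\big(2|x|^2+2|x-u_j|^2\big)\le4\mu|x|^2+2\sum_jc_j|x-u_j|^2 .
\]
So the quadratic form $\frac\mu2|x|^2+\sum_j\frac{c_j}2|x-u_j|^2-\frac18|v|^2$ is nonnegative, and hence jointly convex in $(x,v)$. Adding $V(x)$ and minimising over $x$ shows that $\widetilde U$ is $\frac14$-strongly convex. In the other direction,
\[
\sum_j\frac{4^j}2|v_j|^2-\widetilde U(v)=\sum_j\frac{c_j}2|u_j|^2-U(u)
\]
is a supremum of affine functions. Thus $\nabla\widetilde U$ is Lipschitz with constant $4^J$ in the Euclidean norm.

At the minimiser $v^*$ of $\widetilde U$, all $u_j$ equal the same point of $B_d$, so $|v^*|^2\le2\mu d\le2p$. Let $\nu\propto e^{-\widetilde U}$. Lemma \ref{lem:ula} yields
\[
\cW_2(\Law(v^T),\nu)\le\sqrt p\,\big(4e^{-hT/4}+12\cdot4^J\sqrt h\big).
\]
The map $v\mapsto x(u)=\prox(\bar u)$ has Euclidean Lipschitz constant at most $\sqrt{2^J/\mu}$. By \eqref{eq:U}, the law of $\bar u$ under $\nu$ is $\pi_{\mu,C}\propto e^{-V_{\mu,C}}$. Hence the second term of \eqref{eq:accuracy} bounds the distance from $\Law(x^T)$ to $\prox_\#\pi_{\mu,C}$. By Lemma \ref{lem:moreau}, the first term bounds the distance from $\prox_\#\pi_{\mu,C}$ to $\pi$.
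\end{proof}

\subsection{The sector condition}

We now regard $\bx=(x^0,\dots,x^T)$ as one vector in $\R^{d(T+1)}$. Solving the linear recursion \eqref{eq:dynu} gives $u_j^t=(E_j\bx)^t+\zeta_j^t$, where
\[
(E_j\bx)^t=\sum_{0\le s<t}\theta_j(1-\theta_j)^{t-1-s}x^s,\qquad
\zeta_j^t=\sqrt{2\theta_j/c_j}\sum_{0\le s<t}(1-\theta_j)^{t-1-s}\xi_j^s .
\]
Define
\[
A=\mu I+\sum_jc_j(I-E_j),\qquad \zeta=\sum_jc_j\zeta_j,\qquad \mathbf V(\bx)=\sum_{t=0}^TV(x^t).
\]
The optimality conditions for \eqref{eq:dynx} at all times then read
\begin{equation}\label{eq:inclusion}
0\in\partial\mathbf V(\bx)+A\bx-\zeta .
\end{equation}
Let $S=\frac12(A+A^\top)$ and $R=\frac12(A-A^\top)$.

\begin{lemma}[Sector condition]\label{lem:sector}
\leavevmode
\begin{enumerate}
\item[i)] There are weights $w_k\in[0,C]$ and $m_t\in[\mu,\mu+C]$ such that, for all $\by$,
\[
\|\by\|_S^2=\sum_{0\le s<t\le T}w_{t-s}|y^t-y^s|^2+\sum_{t=0}^Tm_t|y^t|^2 .
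\]
Moreover, $\mu I\preceq S\preceq(\mu+2C)I$.
\item[ii)] For all $\by$, we have $\|S^{-1}R\by\|_S\le10\,\|\by\|_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Let $w_k=\frac12\sum_jc_j\theta_j(1-\theta_j)^{k-1}$, so that $2\sum_{k\ge1}w_k=C$. Then
\[
\langle\by,A\by\rangle=(\mu+C)\sum_t|y^t|^2-2\sum_{s<t}w_{t-s}\langle y^t,y^s\rangle .
\]
The identity follows with $m_t=\mu+C-\sum_{s\ne t}w_{|t-s|}$. The bounds on $S$ follow because the off-diagonal entries in each row have absolute values summing to at most $C$.

ii) Extend all sequences by zero to $t\in\mathbb Z$. The bilinear form of $A$ is that of a convolution operator with symbol
\[
a(\omega)=\mu+\sum_jc_ja_j(\omega),\qquad a_j(\omega)=\frac{1-e^{i\omega}}{1-(1-\theta_j)e^{i\omega}} .
\]
The forms of $S$ and $R$ have symbols $\re a$ and $i\im a$. Suppose that
\begin{equation}\label{eq:symbol}
|\im a(\omega)|\le10\re a(\omega)\qquad\text{for all }\omega .
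\end{equation}
Parseval's identity and the Cauchy--Schwarz inequality then give $\langle\bz,R\by\rangle\le10\|\bz\|_S\|\by\|_S$, and the choice $\bz=S^{-1}R\by$ proves the claim.

To verify \eqref{eq:symbol}, put $r=|1-e^{i\omega}|$, so that $|\sin\omega|\le r$. A direct computation gives
\[
\re a_j=\frac{(1-\theta_j/2)\,r^2}{\theta_j^2+(1-\theta_j)r^2}\ge0,\qquad
|\im a_j|=\frac{\theta_j|\sin\omega|}{\theta_j^2+(1-\theta_j)r^2}.
\]
If $\theta_j\le r$, these formulas show that
\begin{equation}\label{eq:slow}
|\im a_j|\le2\re a_j\qquad\text{and}\qquad\re a_j\ge\tfrac12 .
\end{equation}
Such indices contribute at most $2\re a$ to $|\im a|$. If other indices exist, let $k$ be the smallest one with $\theta_k>r$. For $j\ge k$ we have $|\im a_j|\le r/\theta_j\le4^{k-j}$, and therefore
\[
\sum_{j\ge k}c_j|\im a_j|\le c_k\sum_{j\ge k}2^{k-j}\le2c_k .
\]
If $k=0$, then $2c_k=2\mu\le2\re a$. If $k\ge1$, then \eqref{eq:slow} gives $2c_k=4c_{k-1}\le8c_{k-1}\re a_{k-1}\le8\re a$. This proves \eqref{eq:symbol}.
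\end{proof}

\subsection{Overall reduction}\label{sec:reduction}

Let $\tau=1/101$, and define
\begin{equation}\label{eq:T}
\cT_\zeta(\bz)=\argmin_{\by\in B_{d(T+1)}}\Big\{\mathbf V(\by)+\langle A\bz-\zeta,\by\rangle+\frac1{2\tau}\|\by-\bz\|_S^2\Big\}.
\end{equation}
By \eqref{eq:inclusion}, the trajectory $\bx$ is a fixed point of $\cT_\zeta$.

\begin{lemma}[Contraction]\label{lem:contraction}
For all $\bz,\bz',\zeta,\zeta'$,
\[
\|\cT_\zeta(\bz)-\cT_{\zeta'}(\bz')\|_S\le\Big(1-\frac1{202}\Big)\|\bz-\bz'\|_S+\frac{|\zeta-\zeta'|}{\sqrt\mu}.
\]
\end{lemma}

\begin{proof}
The point $\cT_\zeta(\bz)$ is the image of $\bz-\tau S^{-1}(A\bz-\zeta)$ under the proximal map of $\tau\mathbf V$ for the norm $\|\cdot\|_S$. That map is nonexpansive in this norm. Let $\by=\bz-\bz'$. Since $\langle\by,R\by\rangle=0$, Lemma \ref{lem:sector} gives
\[
\|\by-\tau S^{-1}A\by\|_S^2=(1-\tau)^2\|\by\|_S^2+\tau^2\|S^{-1}R\by\|_S^2\le\big((1-\tau)^2+100\tau^2\big)\|\by\|_S^2=(1-\tau)\|\by\|_S^2 .
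\]
To conclude, use $\sqrt{1-\tau}\le1-\tau/2$ and $\|S^{-1}(\zeta-\zeta')\|_S\le|\zeta-\zeta'|/\sqrt\mu$.
\end{proof}

\begin{theorem}\label{thm:reduction}
Let $\delta\in(0,\frac12)$ and $N=dL/\delta$. A random point $\hat X\in B_d$ with $\cW_1(\Law(\hat X),\pi)\le\delta$ can be generated by finding $\eta$-minimisers of $O(\log N)$ pairwise convex programs, one after another. The parameters of these programs and $1/\eta$ are $N^{O(1)}$. All other computations take depth $(\log N)^{O(1)}$ and work $N^{O(1)}$.
\end{theorem}

\begin{proof}
Choose $\mu$, $J$, $h$ and $T$, in this order, so that Proposition \ref{prop:accuracy} applies and the right-hand side of \eqref{eq:accuracy} is at most $\delta/2$. We may take $\mu$ and $h$ to be powers of two, with $1/\mu$, $2^J$, $1/h$ and $T$ all of size $N^{O(1)}$.

We first replace the Gaussian noise by random bits. A normalised sum of $k$ independent signs is bounded by $\sqrt k$, and it is within $\cW_1$-distance $O(k^{-1/2})$ of a standard Gaussian \cite[Chapter 3]{CGS}. Use such a sum for each coordinate of each $\xi_j^t$. The vector $\zeta$ is a linear function of these coordinates, with coefficients at most $\sqrt{2C}$. Hence, for any prescribed constant $c$, a polynomial choice of $k$ produces a dyadic vector $\tilde\zeta$ that can be coupled with $\zeta$ so that
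\[
|\tilde\zeta|\le N^{O(1)}\quad\text{always},\qquad \E|\tilde\zeta-\zeta|\le N^{-c}.
\]

Set $\bz_0=0$, and let $\bz_{\ell+1}$ be any $\eta$-minimiser of the program that defines $\cT_{\tilde\zeta}(\bz_\ell)$. By Lemma \ref{lem:sector} i), its objective is, up to a constant, a sum of the following terms:
\begin{itemize}
\item the functions $\psi_{ij}(y_i^t,y_j^t)$;
\item the functions $\frac{w_{t-s}}{2\tau}\big((y_i^t-z_{\ell,i}^t)-(y_i^s-z_{\ell,i}^s)\big)^2$;
\item convex quadratic functions of a single coordinate $y_i^t$.
\end{itemize}
It is thus a pairwise convex program with polynomial parameters, and its coefficients can be computed in polylogarithmic depth.

The objective is $\tau^{-1}$-strongly convex for $\|\cdot\|_S$, so $\|\bz_{\ell+1}-\cT_{\tilde\zeta}(\bz_\ell)\|_S\le\sqrt\eta$. Lemma \ref{lem:contraction} and $\bx=\cT_\zeta(\bx)$ now give, for every realisation of the noise,
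\[
\|\bz_\ell-\bx\|_S\le\Big(1-\frac1{202}\Big)^{\ell}\sqrt{(\mu+2C)\,d(T+1)}+202\Big(\sqrt\eta+\frac{|\tilde\zeta-\zeta|}{\sqrt\mu}\Big).
\]
Let $\hat X=z_\ell^T$ be the component of $\bz_\ell$ at time $T$. Then $|\hat X-x^T|\le\mu^{-1/2}\|\bz_\ell-\bx\|_S$. Suitable choices $\ell=O(\log N)$, $\eta=N^{-O(1)}$ and $c=O(1)$ make $\E|\hat X-x^T|\le\delta/2$.
\end{proof}

\section{Minimum cuts for pairwise convex programs}\label{sec:cuts}

In this section we fix a program as in Definition \ref{def:program} and an accuracy $\eta\in(0,\frac12)$, and we write $N=nmL/\eta$. We may assume that $L$ is an integer. A \emph{cut computation} means finding a minimum cut in a directed graph whose size and integer capacities are $N^{O(1)}$.

\subsection{Interactions of constant sign}

Call a $C^2$ function $\phi$ of two variables \emph{submodular} if $\partial_{12}\phi\le0$ everywhere, and \emph{supermodular} if $\partial_{12}\phi\ge0$ everywhere. We call it \emph{signed} if it is known to be one or the other.

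\begin{lemma}\label{lem:signed}
If all terms of a pairwise convex program are signed, then one cut computation finds a dyadic $\eta$-minimiser.
\end{lemma}

\begin{proof}
Write the objective as $G(x)=\sum_e\phi_e(x_i,x_j)$, where $i=i(e)$ and $j=j(e)$. For $p,q\in B_n$ let
\[
\Psi(p,q)=\sum_{\phi_e\text{ submodular}}\big[\phi_e(p_i,p_j)+\phi_e(-q_i,-q_j)\big]+\sum_{\text{remaining }e}\big[\phi_e(p_i,-q_j)+\phi_e(-q_i,p_j)\big].
\]
Every term of $\Psi$ is submodular in its two variables. We have $\Psi(x,-x)=2G(x)$, and convexity gives $\Psi(p,q)\ge2G(\frac{p-q}2)$. Therefore, if $(p,q)$ is an $\eta$-minimiser of $\Psi$, then $\frac{p-q}2$ is an $\eta$-minimiser of $G$.

Restrict the $2n$ variables to a uniform dyadic grid $-1=t_0<\dots<t_K=1$. With $K=N^{O(1)}$, this raises the minimum by at most $\eta/2$. For a variable $\alpha$ and $1\le k\le K$, let $b_{\alpha,k}\in\{0,1\}$ indicate that its value is at least $t_k$. By telescoping, a term $\phi$ in the variables $\alpha,\beta$ equals an affine function of these bits plus
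\[
\sum_{k,l=1}^K\Delta_{kl}\,b_{\alpha,k}\,b_{\beta,l},\qquad
\Delta_{kl}=\int_{t_{k-1}}^{t_k}\int_{t_{l-1}}^{t_l}\partial_{12}\phi\le0 .
\]
Since $-bb'=b(1-b')-b$, the function $\Psi$ is a constant plus a nonnegative combination of expressions $b(1-b')$, $b$ and $1-b$. This is the cut function of a directed graph with one vertex for each bit, where the bits equal to $1$ lie on the side of the source.

Each capacity is a linear combination of polynomially many values of the $\phi_e$, with bounded coefficients. Approximate it by a nonnegative integer multiple of a small dyadic unit $N^{-O(1)}$, so that no cut value changes by more than $\eta/4$. Finally, enforce $b_{\alpha,k+1}\le b_{\alpha,k}$ by an arc whose capacity exceeds the sum of all the capacities above. After rescaling, all capacities are polynomially bounded integers, and a minimum cut gives an $\eta$-minimiser of $\Psi$.
\end{proof}

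\subsection{Signed approximation of Fenchel--Young gaps}

Let $\rho\in(0,1)$ be a power of two with $1/\rho\le N^{O(1)}$, to be chosen later. Put
\[
\cY=\rho\mathbb Z^2\cap[-L,L]^2,\qquad k_0=5+4\lfloor\log_2(2L/\rho)\rfloor,\qquad \kappa_0=2k_0,\qquad \rho'=\frac{\rho}{\lceil\log(1+|\cY|)\rceil}.
\]
For a convex $L$-Lipschitz function $f:B_2\to\R$, let $f^*(g)=\max_{z\in B_2}\{\langle g,z\rangle-f(z)\}$. This conjugate is $1$-Lipschitz. By maximising over a fine grid, we can tabulate in parallel numbers $\varphi(g)$, $g\in\cY$, with $|\varphi(g)-f^*(g)|\le\rho$.

\begin{lemma}\label{lem:surrogate}
Let $y\in\cY$, and let $D(z)=f(z)+f^*(y)-\langle y,z\rangle\ge0$. There is a function $H$ on $\R^2$, a sum of at most $k_0$ smooth convex signed functions, such that for all $z\in B_2$,
\begin{equation}\label{eq:surrogate}
\frac{D(z)-4\rho}{\kappa_0}\le H(z)\le D(z)+3\rho,\qquad y+\nabla H(z)\in[-L,L]^2,\qquad \nabla^2H(z)\preceq\frac{8L^2}{\rho'}I .
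\end{equation}
The summands are $2L$-Lipschitz. They and their gradients can be evaluated to inverse polynomial accuracy in polylogarithmic depth and polynomial work.
\end{lemma}

\begin{proof}
For $g\in\cY$, define the affine function $\ell_g(z)=\langle g-y,z\rangle-\varphi(g)+\varphi(y)$. We claim that
\begin{equation}\label{eq:minorants}
D-4\rho\le\max_{g\in\cY}\ell_g\le D+2\rho\qquad\text{on }B_2 .
\end{equation}
The upper bound follows from $\langle g,z\rangle-f^*(g)\le f(z)$. For the lower bound, let $z$ be an interior point. A subgradient of $f$ at $z$ lies in $[-L,L]^2$, so some $g\in\cY$ is within $\rho/2$ of it in each coordinate. For this $g$ we have $\langle g,z\rangle-f^*(g)\ge f(z)-2\rho$. Replacing $f^*$ by $\varphi$ costs another $2\rho$, and continuity extends the bound to the boundary.

Write $g-y=(a_g,b_g)$. We partition $\cY$ into at most $k_0$ classes. One class consists of the $g$ with $b_g=0$, and for these we set $\gamma_g=1$. For the others, $\rho\le|b_g|\le2L$. We group them by the sign of $b_g$, by whether $a_g\ge0$, and by the integer $l=\lfloor\log_2(|b_g|/\rho)\rfloor$, and we set $\gamma_g=2^l\rho/|b_g|\in(\frac12,1]$. On each class $\cC$, the product $\gamma_gb_g$ takes a single value $b_\cC$. Define
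\[
H_\cC(z)=\rho'\log\Big(1+\sum_{g\in\cC}e^{\gamma_g\ell_g(z)/\rho'}\Big),\qquad H=\frac1{k_0}\sum_\cC H_\cC .
\]
Each $H_\cC$ is smooth and convex. By the choice of $\rho'$,
\[
\tfrac12\max_{g\in\cC}(\ell_g)_+\le H_\cC\le\max_{g\in\cC}(\ell_g)_++\rho .
\]
Together with \eqref{eq:minorants} and $D\ge0$, this proves the first assertion in \eqref{eq:surrogate}.

Fix $z$. Let $p_g$ be the share of the term $g$ in the argument of the logarithm, and let $P=\sum_{g\in\cC}p_g<1$. Consider the random vector that equals $\gamma_g(g-y)$ with probability $p_g$ and $0$ with probability $1-P$. Its mean is $\nabla H_\cC(z)$ and its covariance matrix is $\rho'\nabla^2H_\cC(z)$. Thus $y+\nabla H(z)$ is a convex combination of points of $\cY$. The Lipschitz bound and the Hessian bound follow from $|a_g|,|b_g|\le2L$. The off-diagonal entry of the covariance matrix is
\[
\rho'\,\partial_{12}H_\cC(z)=(1-P)\,b_\cC\sum_{g\in\cC}p_g\gamma_ga_g .
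\]
Within a class, the $a_g$ are either all nonnegative or all negative. So $H_\cC$ is signed, and its sign can be read off from the class.

For evaluation, factor out the largest exponential. It then remains to compute exponentials of nonpositive numbers and the logarithm of a number in $[1,1+|\cY|]$.
\end{proof}

\subsection{Overall optimisation result}

\begin{proposition}\label{prop:opt}
A dyadic $\eta$-minimiser of any pairwise convex program can be found with $O(\log^2N)$ consecutive cut computations. All other computations take depth $(\log N)^{O(1)}$ and work $N^{O(1)}$.
\end{proposition}

\begin{proof}
We maintain a dual point $y=(y_e)\in\cY^m$, starting from $y=0$. Define
\[
\Phi(y)=-\sum_ef_e^*(y_e)+\min_{x\in B_n}\sum_e\langle y_e,x_e\rangle,\qquad
D_0(x)=\sum_e\langle y_e,x_e\rangle-\min_{x'\in B_n}\sum_e\langle y_e,x'_e\rangle .
\]
Let $D_e$ and $H_e$ be the functions of Lemma \ref{lem:surrogate} for $f_e$ and $y_e$. Then
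\[
F(x)-\Phi(y)=D_0(x)+\sum_eD_e(x_e),
\]
and all terms on the right are nonnegative. In particular, the gap $\Gamma(y)=\min F-\Phi(y)$ is nonnegative. Initially $\Gamma(0)\le4Lm$.

\emph{Primal step.} Consider $G(x)=D_0(x)+\sum_eH_e(x_e)$. By \eqref{eq:surrogate},
\begin{equation}\label{eq:Glower}
G(x)\ge\kappa_0^{-1}\big(F(x)-\Phi(y)-4m\rho\big).
\end{equation}
The function $G$ is a pairwise convex program with signed terms, and $\nabla^2G\preceq\beta I$ with $\beta=8mL^2/\rho'$. Use Lemma \ref{lem:signed} to find an $\eta'$-minimiser $\tilde x$ of $G$, where $\eta'=\rho^2/(8n\beta)$. For $x\in B_n$ and $t\in(0,1]$, smoothness gives
\[
-\eta'\le G(\tilde x+t(x-\tilde x))-G(\tilde x)\le t\langle\nabla G(\tilde x),x-\tilde x\rangle+2n\beta t^2 .
\]
Taking $t=\rho/(4n\beta)$, we obtain
\begin{equation}\label{eq:stationary}
\min_{x\in B_n}\langle\nabla G(\tilde x),x-\tilde x\rangle\ge-\rho .
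\end{equation}

\emph{Dual step.} Let $y_e'=y_e+\nabla H_e(\tilde x_e)$, which lies in $[-L,L]^2$. For $z\in B_2$, the upper bound in \eqref{eq:surrogate} and the convexity of $H_e$ give
\[
f_e(z)+f_e^*(y_e)-\langle y_e,z\rangle\ge H_e(\tilde x_e)+\langle\nabla H_e(\tilde x_e),z-\tilde x_e\rangle-3\rho .
\]
Rearranging and minimising over $z$ shows that
\[
-f_e^*(y_e')\ge-f_e^*(y_e)+H_e(\tilde x_e)-\langle\nabla H_e(\tilde x_e),\tilde x_e\rangle-3\rho .
\]
Sum over $e$ and add $\min_x\sum_e\langle y_e',x_e\rangle$ to both sides. Since $D_0$ is affine, this yields
\[
\Phi(y')\ge\Phi(y)+\min_{x\in B_n}\big\{G(\tilde x)+\langle\nabla G(\tilde x),x-\tilde x\rangle\big\}-3m\rho\ge\Phi(y)+G(\tilde x)-4m\rho ,
\]
where the last step uses \eqref{eq:stationary}. The next dual point is any $y''\in\cY^m$ within $\rho$ of $y'$ in every coordinate, so approximate gradients suffice to compute it. This rounding changes $\Phi$ by at most $4m\rho$. With \eqref{eq:Glower} and $\kappa_0\ge4$, we arrive at
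\begin{equation}\label{eq:progress}
\Phi(y'')-\Phi(y)\ge\kappa_0^{-1}\big(F(\tilde x)-\Phi(y)\big)-9m\rho .
\end{equation}

\emph{Conclusion.} Inserting $F(\tilde x)\ge\min F$ and $\Phi(y'')\le\min F$, respectively, into \eqref{eq:progress} gives
\[
\Gamma(y'')\le(1-\kappa_0^{-1})\Gamma(y)+9m\rho,\qquad F(\tilde x)-\min F\le\kappa_0\big(\Gamma(y)+9m\rho\big).
\]
After $r$ rounds, $\Gamma\le4Lm\,e^{-r/\kappa_0}+9\kappa_0m\rho$. The next primal point therefore satisfies
\[
F(\tilde x)-\min F\le4\kappa_0Lm\,e^{-r/\kappa_0}+18\kappa_0^2m\rho .
\]
Since $\kappa_0=O(\log(L/\rho))$, we can choose $\rho=N^{-O(1)}$ with $36\kappa_0^2m\rho\le\eta$. Then $\kappa_0=O(\log N)$, and $r=\lceil\kappa_0\log(8\kappa_0Lm/\eta)\rceil=O(\log^2N)$ rounds make the right-hand side at most $\eta$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Combine Theorem \ref{thm:reduction}, at accuracy $\delta/2$, with Proposition \ref{prop:opt}. The resulting sampler makes $O(\log^3(dL/\delta))$ consecutive cut computations. We perform them by Theorem \ref{thm:KUW}, with total failure probability at most $\delta/(4\sqrt d)$, and return $0$ in case of failure. Since $B_d$ has diameter $2\sqrt d$, we obtain a dyadic point $\hat X\in B_d$ with
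\begin{equation}\label{eq:W1}
\cW_1(\Law(\hat X),\pi)\le\delta,\qquad\text{in depth }(\log(dL/\delta))^{O(1)}\text{ and work }(dL/\delta)^{O(1)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sample}]
Let $\sigma$ be the largest power of two not exceeding $\varepsilon/(4d\Lambda)$, and apply \eqref{eq:W1} with $\delta=\varepsilon\sigma/\sqrt d$. By Lemma \ref{lem:jitter}, the total variation error is at most $\varepsilon/2+\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
For $\beta\in[0,1]$, let $\pi_\beta\propto e^{-\beta V}$ on $B_d$, and let $e(\beta)=\int V\dd\pi_\beta$. Then
\[
\log Z=d\log2-\int_0^1e(\beta)\dd\beta .
\]
The function $e$ is non-increasing, and $|V|\le b:=d^2L$ on $B_d$. Put $q=\lceil64b^2/\varepsilon^2\rceil$. For $k=1,\dots,q$, independently and in parallel, draw $\hat X_k$ by \eqref{eq:W1} with target $\pi_{k/q}$ and $\delta=\varepsilon/(4\sqrt d\,\Lambda)$. We return $d\log2-q^{-1}\sum_kV(\hat X_k)$, computed to accuracy $\varepsilon/4$.

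The Riemann sum differs from the integral by at most $2b/q\le\varepsilon/4$. The sampling bias is at most $\sqrt d\,\Lambda\delta=\varepsilon/4$. The estimator has variance at most $b^2/q$, so by Chebyshev's inequality it lies within $\varepsilon/4$ of its mean with probability at least $3/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:volume}]
Let $\lambda=\lceil4d/(r\varepsilon)\rceil$ and $V=\lambda\sum_k(\chi_k)_+$. After grouping terms by pairs of coordinates and subtracting their values at $0$, Assumption \ref{ass} holds with Lipschitz constant $\lambda mL$.

Suppose that $x\in B_d$ satisfies $V(x)\le t$, and put $s=t/(\lambda r)$. Then $\chi_k(x)\le sr$ for every $k$. By convexity, $(x+sx_0)/(1+s)\in\cK$. Hence $\vol\{V\le t\}\le(1+s)^d\vol\cK$, and
\[
\vol\cK\le Z=\int_0^\infty e^{-t}\vol\{V\le t\}\dd t\le\frac{\vol\cK}{1-d/(\lambda r)}\le\frac{\vol\cK}{1-\varepsilon/4}.
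\]
So $\pi$ is within total variation $\varepsilon/4$ of the uniform law on $\cK$, and $|\log Z-\log\vol\cK|\le\varepsilon/2$. Now apply Theorems \ref{thm:sample} and \ref{thm:count} with accuracy $\varepsilon/2$.
\end{proof}

\begin{remark}[The polynomial bound on $L$]
If $L$ may be exponentially large, estimating $\log Z$ is P-hard. Take a network with integer capacities $c_{ij}$ written in binary. Fix the variables at the source and the sink to $1$ and $-1$, and let $V=\lambda\sum c_{ij}(x_i-x_j)_+$. Integrating over level sets shows that $\min V$ is $2\lambda$ times the minimum cut value. With $\Lambda=\lambda\sum c_{ij}$, the bound $V(x)\le\min V+\Lambda|x-x^*|_1$ at a minimiser $x^*$ gives
\[
\min V-d\log2\le-\log Z\le\min V+d\log(2\Lambda).
\]
For a suitable $\lambda$ polynomial in the input length, an estimate of $\log Z$ to within $1$ therefore determines the maximum flow value, whose computation is P-complete \cite{GSS}.
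\end{remark}

\begin{remark}[Scope]
We have not optimised the exponents. The work is a large polynomial, including in $1/\varepsilon$, so the results are statements about complexity rather than practical algorithms. They do not cover terms in three variables, which can express arbitrary linear constraints through auxiliary partial sums. Nor do they cover flow or transportation polytopes.
\end{remark}

\section{Appendix}\label{sec:appendix}

\subsection{The unadjusted Langevin algorithm}

The following estimate is a standard one (compare \cite{DK}). We include the proof because our potential is only $C^{1,1}$.

\begin{lemma}\label{lem:ula}
Let $U:\R^p\to\R$ be $\frac14$-strongly convex with minimiser $v^*$, and suppose that $|\nabla U(v)-\nabla U(v')|\le M|v-v'|$ for all $v,v'$. Let $\nu\propto e^{-U}$ and $0<h\le1/M$. If $v^0=0$ and $v^{t+1}=v^t-h\nabla U(v^t)+\sqrt{2h}\,\xi^t$ with independent standard Gaussians $\xi^t$, then
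\[
\cW_2(\Law(v^T),\nu)\le e^{-hT/4}\big(|v^*|+2\sqrt p\big)+12M\sqrt{hp}.
\]
\end{lemma}

\begin{proof}
Integration by parts gives $\int|\nabla U|^2\dd\nu=\int\Delta U\dd\nu\le Mp$, and also
\[
\tfrac14\int|v-v^*|^2\dd\nu\le\int\langle\nabla U,v-v^*\rangle\dd\nu=p .
\]
Let $Y$ be the stationary solution of $\dd Y_s=-\nabla U(Y_s)\dd s+\sqrt2\dd W_s$, and take $\sqrt h\,\xi^t=W_{(t+1)h}-W_{th}$. For $0\le s\le h$,
\[
\|Y_{th+s}-Y_{th}\|_{L^2}\le h\sqrt{Mp}+\sqrt{2hp}\le3\sqrt{hp}.
\]
The map $v\mapsto v-h\nabla U(v)$ is a contraction with factor $1-h/4$. The errors $e_t=\|v^t-Y_{th}\|_{L^2}$ therefore satisfy
\[
e_{t+1}\le(1-h/4)\,e_t+3Mh\sqrt{hp},\qquad e_0\le|v^*|+2\sqrt p .
\]
Iterating this inequality proves the claim.
\end{proof}

\subsection{Auxiliary lemmas on smoothing}

Both lemmas rely on the following observation. If $g=e^{-w}$ on $[-1,1]$, where $w$ is $\Lambda$-Lipschitz and $\Lambda\ge1$, then
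\begin{equation}\label{eq:oned}
\max g\le2\Lambda\int_{-1}^1g .
\end{equation}
Indeed, an interval of length $1$ fits on one side of the maximiser, and $\int_0^1e^{-\Lambda s}\dd s\ge1/(2\Lambda)$.

\begin{lemma}[Moreau envelope]\label{lem:moreau}
Let $\pi_{\mu,C}\propto e^{-V_{\mu,C}}$, with $V_{\mu,C}$ as in \eqref{eq:moreau}. If $C\ge\Lambda^2$, then
\[
\cW_1(\prox_\#\pi_{\mu,C},\,\pi)\le d^{3/2}\big(\mu+16\Lambda/\sqrt C\big).
\]
\end{lemma}

\begin{proof}
Let $Z_\mu$ and $Z_{\mu,C}$ be the integrals of $e^{-V_\mu}$ and $e^{-V_{\mu,C}}$, and let $P$ be the coordinatewise projection onto $B_d$. For $x\in B_d$ we have
\[
|x-z|^2\ge|x-Pz|^2+|z-Pz|^2,\qquad V_\mu(x)\ge V_\mu(Pz)-\sqrt d\,\Lambda|x-Pz| .
\]
Consequently,
\[
V_{\mu,C}(z)\ge V_\mu(Pz)+\frac C2|z-Pz|^2-\frac{d\Lambda^2}{2C}.
\]
In one dimension, \eqref{eq:oned} and $\int_0^\infty e^{-Cs^2/2}\dd s\le\frac32C^{-1/2}$ give
\[
\int_\R g(Ps)\,e^{-\frac C2(s-Ps)^2}\dd s\le\Big(1+\frac{6\Lambda}{\sqrt C}\Big)\int_{-1}^1g .
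\]
Applying this to one coordinate after another, we find
\[
\log\frac{Z_{\mu,C}}{Z_\mu}\le\frac{d\Lambda^2}{2C}+\frac{6d\Lambda}{\sqrt C}\le\frac{7d\Lambda}{\sqrt C}.
\]
On $B_d$ we have $V_{\mu,C}\le V_\mu\le V+\mu d/2$, and $Z_\mu\le Z$. It follows that $\pi_{\mu,C}\ge e^{-\gamma}\pi$ as measures, where $\gamma=\mu d/2+7d\Lambda/\sqrt C$. Hence $\TV(\pi_{\mu,C},\pi)\le\gamma$. Since $\prox$ takes values in $B_d$, this gives $\cW_1(\prox_\#\pi_{\mu,C},\prox_\#\pi)\le2\sqrt d\,\gamma$.

Finally, for $z\in B_d$, comparing $\prox(z)$ with the competitor $z$ in \eqref{eq:moreau} shows that $|\prox(z)-z|\le2\sqrt d\,\Lambda/C$. Thus $\cW_1(\prox_\#\pi,\pi)\le2\sqrt d\,\Lambda/C$, and the triangle inequality completes the proof.
\end{proof}

\begin{lemma}[From Wasserstein distance to total variation]\label{lem:jitter}
If $\cW_1(\Law(\hat X),\pi)\le\delta$, and $\Xi$ is uniform on $B_d$ and independent of $\hat X$, then for every $\sigma>0$,
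\[
\TV\big(\Law(\hat X+\sigma\Xi),\pi\big)\le\frac{\sqrt d\,\delta}{2\sigma}+2d\Lambda\sigma .
\]
\end{lemma}

\begin{proof}
Couple $\hat X$ optimally with $X\sim\pi$, independently of $\Xi$. Translating the uniform law on $\sigma B_d$ by a vector $a$ moves it by at most $|a|_1/(2\sigma)$ in total variation. This bounds the distance between the laws of $\hat X+\sigma\Xi$ and $X+\sigma\Xi$ by the first term.

Along a line parallel to a coordinate axis, the density $g$ of $\pi$, extended by zero, is unimodal. By \eqref{eq:oned}, its variation along that line is $2\max g\le4\Lambda\int g$. Translating one coordinate at a time, we obtain $\TV(\Law(X+a),\pi)\le2\Lambda|a|_1$. Averaging over $a=\sigma\Xi$ gives the second term.
\end{proof}

\end{document}
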